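# Finite-time blow-up for the inviscid and supercritical SQG equations with a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the surface quasi-geostrophic equation on the torus can blow up in finite time under a force that is smooth in space and time. This holds without dissipation, and with dissipation $\Lambda^\gamma$ for every supercritical exponent $\gamma<1$. The force vanishes to infinite order at the singular time. The solution stays bounded, but it is unbounded in every Hölder norm.

## 1. Introduction

On $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ consider

$$\partial_t\theta+u[\theta]\cdot\nabla\theta+\kappa\Lambda^\gamma\theta=f,\qquad u[\theta]=\nabla^\perp\Lambda^{-1}\theta. \tag{1.1}$$

Here $\Lambda=(-\Delta)^{1/2}$, all powers of $\Lambda$ annihilate constants, and $(v_1,v_2)^\perp=(-v_2,v_1)$.

**Theorem.** *Let $0\le\gamma<1$ and $\kappa\ge0$.*

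*(a) For every mean-zero $\theta_0\in C^\infty(\mathbb T^2)$ and every $T_*>0$ there is a mean-zero force $f\in C^\infty([0,\infty)\times\mathbb T^2)$, vanishing for $t\ge T_*$, such that the solution of (1.1) with datum $\theta_0$ is smooth and bounded on $[0,T_*)\times\mathbb T^2$ and*

$$\limsup_{t\uparrow T_*}\|\theta(t)\|_{C^\alpha}=\infty\qquad\text{for every }\alpha>0.$$

*(b) For every $N$ and $\varepsilon>0$ there are $\theta_0$ and $T_*$ for which this holds with $\|f\|_{C^N_{t,x}}\le\varepsilon$.*

We do not prove blow-up with $f=0$.

### Previous results

Constantin, Majda and Tabak [1] raised the blow-up question for SQG. For $\kappa>0$ and $\gamma=1$, smooth solutions are global, by Kiselev–Nazarov–Volberg [2] and Caffarelli–Vasseur [3]; see [4] for the forced equation. Global regularity persists for logarithmically supercritical dissipation [5].

For $0<\gamma<1$, solutions bounded in $C^\alpha$ with $\alpha>1-\gamma$ are smooth [6], and unforced solutions are eventually regular [7]. Coti Zelati and Vicol [8] proved that data of any given size yield global unforced solutions when $\gamma$ is close enough to $1$. In the opposite direction, exponential growth is known without dissipation [9], and instantaneous loss of regularity is known for non-smooth data [10].

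The closest blow-up theorem is due to Córdoba, Domínguez, Lucas-Manchón and Martínez-Zoroa [11]. It treats inviscid generalized SQG equations whose velocity is strictly more singular than that of SQG, with a force in $L^1_tH^s$ for $s$ slightly above the well-posedness threshold. SQG itself is excluded. Blow-up with a smooth force, or with no force, has recently been obtained for the porous medium, Euler and Navier–Stokes equations [12–15].

To my knowledge, blow-up of smooth solutions of (1.1) was not known for any $\gamma$ or $\kappa$, with a force in any class where the equation is locally well posed. The theorem gives it with a $C^\infty$ force in the whole supercritical range. It also shows that in this range the maximum principle cannot be improved to any Hölder estimate that tolerates smooth forces.

### The mechanism

We follow the layer-cascade strategy of Córdoba and Martínez-Zoroa [12] (see also [16]): each oscillatory layer amplifies the next, and errors are corrected to ever higher order. The obstacle for SQG, explained in [11], is that the multiplier is odd. A wave much shorter than its background therefore does not grow in amplitude. Two ideas overcome this.

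1. **Birth of a layer.** The steady state $\cos(K\cdot x)$ is unstable to a wave whose wave vector $P$ is slightly shorter than $K$. This is the instability of Kolmogorov flow [17]. A weak ambient shear sweeps $|P|$ upward through $|K|$, and the wave becomes a Gaussian pulse in time, in the manner of Hörmander's quasimodes [18]. The pulse grows from a seed smaller than every power of the frequency. When it decays, it leaves a wave of polynomial size on the lines $\sin(K\cdot x)=0$.

2. **Layers in pairs.** We create two layers in quick succession and then shear them together for a long time. The ratio of their gradients changes only logarithmically, so the first can supply the weak shear that the second needs for the next birth. The gain in frequency is an arbitrarily large power of the loss in amplitude. This is why every $\gamma<1$ is reached.

## 2. Asymptotic calculus

### 2.1. Regular functions

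Fix $p\ge10$ with $p(1-\gamma)\ge4$, and fix $L\ge50p$. Until the final proof, all objects depend on a parameter $M$ tending to infinity along a sequence. Put

$$\delta=M^{-r},\qquad R=\delta^{-L},\qquad T=M^{1.1},\qquad \ell=12/13.$$

All scale parameters below lie between two fixed powers of $M$. We write $\|\cdot\|$ for the supremum norm, and $X\sim Y$ if $X/Y\to1$ uniformly. The letter $c$ in $M^{-c}$ denotes a positive constant. We also write:

- $X\prec Y$, or $X=O_\prec(Y)$, if $|X|\le C_{\eta,N}M^\eta(Y+M^{-N})$ for all $\eta,N>0$;
- $X\lessapprox Y$, or $X=O_*(Y)$, if $X\prec M^CY$ with an *absolute* constant $C$, independent of $r,p,L$.

Only finitely many such constants $C$ occur. We fix $r$ so large that $M^C\delta\le M^{-100}$ for all of them.

A smooth function is *moderate* if each derivative is bounded by a power of $M$. It is *negligible* if each derivative is $O(M^{-N})$ for every $N$. The sign $\equiv$ means equality up to a negligible function. By interpolation, a moderate $F$ with $\|F\|\prec0$ is negligible.

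Assign to each variable a *cost* $Q_i>0$. A function is *regular* if $\partial^\alpha F\prec M^BQ^\alpha$ for all $\alpha$, with $B$ independent of $\alpha$. A set is *thick* if it is a closed product whose factors are unions of intervals of length $1/Q_i$ (squares, for the variable $x$). All our domains are thick. We use three facts.

**(R1)** If $F$ is regular on a thick set, then on that set
$$\partial^\alpha F\prec Q^\alpha\sup|F|.$$
This follows from $\|\partial^\alpha F\|\lesssim\|F\|^{1-|\alpha|/n}\|F\|_{C^n}^{|\alpha|/n}$ on rescaled boxes, with $n$ large. It also applies with some variables frozen. So for regular functions we only need to estimate suprema.

**(R2)** Measure distances in the units $1/Q_i$. By Taylor's formula, a regular function is negligible within distance $M^{-c}$ of an open set on which it vanishes.

**(R3)** Suppose $F_n$ is regular and $\|F_n\|\prec M^{-c_n}$ with $c_n\to\infty$. Then $\sum F_n$ has a regular asymptotic sum, unique up to $\equiv$. Indeed, sum over $n\le n(M)$, where $n(M)\to\infty$ slowly enough. In particular, if a linear map $\mathcal A$ preserves regularity and $\|\mathcal AF\|\prec M^{-c}\|F\|$, then the Neumann series inverts $1+\mathcal A$ up to $\equiv$.

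**Lemma 1.** *Consider a linear space of regular functions, closed under asymptotic sums, with a weighted supremum norm. Let $\mathcal T$ map its ball $\|Y\|\le\delta$ into the space, modulo $\equiv$, with $\|\mathcal TY\|\prec M^{-c}\delta$. Suppose that the same holds for families depending regularly on a parameter $\lambda\in[-1,1]$ of cost $1$, and that $\mathcal T$ commutes with evaluation in $\lambda$. Then $\mathcal TY\equiv Y$ for some $Y$.*

*Proof.* Let $\|Y_1\|\le\delta/2$ and $\|Y_2-Y_1\|\le d\le\delta/2$, with $d$ a power of $M$. The family $Y_1+\lambda\delta(Y_2-Y_1)/(2d)$ is regular and lies in the ball. Applying (R1) in $\lambda$ to its image gives $\|\mathcal TY_2-\mathcal TY_1\|\prec M^{-c}d$. Hence the iterates $\mathcal T^n0$ have an asymptotic limit, which is a fixed point. ∎

The *residual* of $\theta$ is the left side of (1.1). Write $g\rightsquigarrow g'$ if there is a moderate $\theta$ on an interval $[0,\tau]$, with negligible residual, such that $\theta(0)\equiv g$ and $\theta(\tau)\equiv g'$.

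**Lemma 2.** *In this situation we can arrange that $\theta(0)=g$, $\theta(\tau)=g'$, and the residual vanishes to infinite order at both ends. Such paths concatenate smoothly, so $\rightsquigarrow$ is transitive.*

*Proof.* Let $g_n$ be the $n$-th time derivative at $0$ dictated by the unforced equation with datum $g$. By induction, $d_n=g_n-\partial_t^n\theta(0)$ is negligible. Add to $\theta$ the series $\sum_n d_nt^n\chi(t/\tau_n)/n!$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ near $0$.

Take $\tau_n=\tau/2$ for $n\le n(M)$, with $n(M)\to\infty$ so slowly that this part of the series is negligible. For $n>n(M)$, take $\tau_n\le\tau/2$ so small that the $n$-th term has $C^{n-1}$ norm at most $M^{-n}$. Do the same at $\tau$. At a junction, the equation determines all time derivatives, so they match. ∎

We shall change units by writing $\theta=A\tilde\theta(Akt,kx)$. This rescales the torus, preserves $\rightsquigarrow$, and replaces $\kappa$ by $\kappa k^{\gamma-1}/A$. The dissipation coefficient in the current units is called $\nu$.

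### 2.2. Towers

Let $J\in\{4,5,6\}$ and introduce angles $\sigma_1,\dots,\sigma_J\in\mathbb T$. Put $z_j=(x,\sigma_1,\dots,\sigma_{j-1})$ and $\partial_j=\partial_{\sigma_j}$. Given frequencies $k_0<\dots<k_J$, the costs of $x$ and of the angles are

$$Q_0=k_0M^{10(J-4)},\qquad Q_j=M^{1+10(J-1-j)}\quad(1\le j<J),\qquad Q_J=M. \tag{2.1}$$

Let $\Phi_j(z_j)$ be regular real functions. For a shift $y\in\mathbb T^J$ define recursively
$$\phi_j(x)=\Phi_j(x,\phi_1(x),\dots,\phi_{j-1}(x))+y_j.$$
The functions $F(x,\phi(x))$ are the *realizations* of $F(x,\sigma)$. When no shift is mentioned, $y=0$.

For each $x$, the map $y\mapsto\phi(x)$ is a diffeomorphism of $\mathbb T^J$. We can therefore define $\nabla F$, $\Lambda^dF$ and $u[F]$ exactly, by applying these operators to every realization. They preserve moderate functions. Explicitly,

$$\nabla=\nabla_x+\sum_jK_j\partial_j,\qquad K_j=\nabla\Phi_j.$$

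We require thick sets $\mathcal U_j$ in the variables $z_j$, with $\mathcal U_{j+1}\subset\mathcal U_j\times\mathbb T$, such that

$$|K_j|\asymp k_j\ \text{ on }\mathcal U_j,\qquad \Xi_j:=Q_0+\sum_{1\le i<j}Q_ik_i\le M^{-c}k_j. \tag{2.2}$$

By (R1), each application of $\nabla$ to a regular function of $z_j$ costs a factor $\Xi_j$ on $\mathcal U_j$.

A *profile of level $j\ge1$* is a regular function of $(z_j,\sigma_j)$ that has mean zero in $\sigma_j$ and vanishes for $z_j\notin\mathcal U_j$. A profile of level $0$ is a regular function of $x$. A *profile* is a sum of these. Profiles form an algebra, because the sets are nested.

A *tower of height $J$* consists of these data and a real profile $W=W_0+\dots+W_J$. Its realization is that of $W$. We write $u_j=u[W_j]$, $u_{<j}=\sum_{i<j}u_i$, and so on. We also put

$$e_j=\frac{K_j}{|K_j|},\qquad \omega_j=K_{j-1}^\perp\cdot K_j,\qquad b_j=\frac{K_{j-1}\cdot K_j}{|K_{j-1}|^2}.$$

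Thus $K_j=b_jK_{j-1}+\omega_jK_{j-1}^\perp/|K_{j-1}|^2$.

**Lemma 3.** *Let $\mathfrak m$ be a multiplier on a torus that is smooth and homogeneous of degree $d$ away from $0$, or a fixed smooth symbol of order $d$ on $\mathbb R^2$. Let $\Xi\le M^{-c}k$ and $\nabla^nF\prec a\Xi^n$ for all $n$. Suppose that on $\operatorname{supp}F$ the real phase $\phi$ satisfies $|\nabla\phi|\asymp k$ and $\nabla^{n+1}\phi\prec k\Xi^n$. Then, as an asymptotic sum in the supremum norm,*

$$e^{-i\phi}\mathfrak m(D)(Fe^{i\phi})(x)=\sum_\alpha\frac{\partial^\alpha\mathfrak m(\nabla\phi(x))}{\alpha!}\,D_{x'}^\alpha\Big(F(x')e^{i[\phi(x')-\phi(x)-\nabla\phi(x)\cdot(x'-x)]}\Big)\Big|_{x'=x},$$

*where $D=-i\nabla$. The term of index $\alpha$ is $O_\prec\big(ak^d(\Xi/k)^{\lceil|\alpha|/2\rceil}\big)$.*

*Proof.* This is the classical stationary phase expansion [19, Ch. VIII], after rescaling. Take a partition of unity at scale $M^{-\eta}/\Xi$, with $\eta<c$. By (R2), we may discard the pieces near the boundary of the support. For each other piece, the frequencies below a small multiple of $k$ contribute negligibly, by integration by parts.

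We may thus cut off $\mathfrak m$ at those frequencies and rescale the piece to unit size. The classical expansion then applies, with large parameter $M^{-\eta}k/\Xi$. For the bound, note that the bracket vanishes to second order. So at most $|\alpha|/2$ of the factors produced by $D^\alpha_{x'}$ come from the phase. ∎

Let $F$ be a profile of level $j\ge1$, and apply the lemma to its modes $e^{im\sigma_j}$. The modes with $|m|\ge M^\eta Q_j$ are negligible, and every term of the expansion is local and regular. Hence $\Lambda^dF$ and $u[F]$ are profiles of level $j$ up to $\equiv$, and we treat them as such.

Let $H_je^{im\sigma_j}=i\operatorname{sgn}(m)e^{im\sigma_j}$. Both $H_j$ and sums of $1/|m|$ lose only logarithms. So for $|d|\le1$,

$$\Lambda^dF\lessapprox k_j^d\|F\|,\qquad |u[F]|+k_j|\partial_j\Lambda^{-1}F|\prec\|F\|,\qquad u[F]=e_j^\perp H_jF+O_\prec\Big(\frac{\Xi_j}{k_j}\|F\|\Big), \tag{2.3}$$

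$$\nabla F=K_j\partial_jF+O_*(\Xi_j\|F\|),\qquad \nabla u[F]=K_j\otimes e_j^\perp\,\partial_jH_jF+O_*(\Xi_j\|F\|). \tag{2.4}$$

At level $0$, Bernstein's inequality gives $u[F]\prec\|F\|$ and $\Lambda^\gamma F\lessapprox k_0^\gamma\|F\|$.

### 2.3. Evolving towers

Now let $\Phi_j$ and $W$ depend regularly on time, with the sets $\mathcal U_j$ fixed. The $k_j$ may depend on $t$, provided they change by a bounded factor on time intervals of length $1/\text{cost}$. The preceding statements remain valid, and the estimates hold at each fixed time. Put

$$V_l=u_l\cdot\nabla_x+\sum_{1\le i\le l}(u_l\cdot K_i)\partial_i,\qquad D_j=\partial_t+\sum_{l<j}V_l.$$

The tower is a *solution* if

$$D_j\Phi_j\equiv0\quad(1\le j\le J),\qquad \partial_tW+\sum_lV_lW+\nu\Lambda^\gamma W\equiv0. \tag{2.5}$$

By induction and the chain rule, the first equations say that $\phi_j$ is transported by $u_{<j}$. They also show that $D_j$ realizes $\partial_t+u_{<j}\cdot\nabla$ on functions of $(t,z_j)$. So the realization of a solution has negligible residual.

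We need one geometric identity. For $e=K/|K|$ define the shear
$$\Sigma_K(u)=e^\perp\cdot(\nabla u+\nabla u^{\mathsf T})e.$$
Let $D=\partial_t+u\cdot\nabla$ with $\operatorname{div}u=0$, and suppose $D\phi=v$ and $D\phi'=0$. Put $K=\nabla\phi$, $P=\nabla\phi'$, $\omega=K^\perp\cdot P$ and $b=K\cdot P/|K|^2$. With $(\nabla u)_{\alpha\beta}=\partial_\alpha u_\beta$, we have $DK=-(\nabla u)K+\nabla v$ and $DP=-(\nabla u)P$. Therefore

$$D\omega=\nabla^\perp v\cdot P,\qquad |K|^2Db=-\omega\,\Sigma_K(u)+\nabla v\cdot(P-2bK). \tag{2.6}$$

## 3. Birth of a layer

A tower of height $J$ is *ripe with amplitude $A$ and frequency $k$* if the following two conditions hold. First, on $\mathcal U_J\times\mathbb T$,
$$|W_J|\le3A,\qquad |\nabla u_{<J}|+|\nabla W_{<J}|\le10M^{-2}Ak.$$
Second, at some point $z_*\in\mathcal U_J$, for all $\sigma_J$,
$$|K_J|=k,\qquad |W_J-A\cos\sigma_J|\le M^{-10}A,\qquad \tfrac12\le\frac{|\Sigma_{K_J}(u_{<J})|}{M^{-2}Ak}\le2.$$

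A profile $F$ of level $j$ is *pure of amplitude $a$* if $\|F\|\sim a$ and its part outside the modes $e^{\pm i\sigma_j}$ is $O_*(\delta a)$.

**Proposition 4.** *Let $J\in\{4,5\}$ and $\delta^3\le\epsilon\le\delta^2$. Consider a solution of height $J$ on $[-T,1/\delta]$, with time cost $\delta$ and $k_J=1$. Suppose that it is ripe at time $-T$ with $A=k=1$, and that*

$$k_{j-1}\le\delta k_j,\qquad \omega_j\lessapprox\delta k_{j-1}k_j\ \text{on }\mathcal U_j,\qquad k_j\|W_j\|\lessapprox1,\qquad k_0\|W_0\|\le\delta,\qquad \nu\le\delta. \tag{3.1}$$

*Then its realization at time $-T$ leads ($\rightsquigarrow$), in time $2T$, to the realization of a tower of height $J+1$ with these properties.*

*(a) The first $J$ phases and sets are those of the given solution at time $T$. The layers $W_0,\dots,W_J$ differ from those of that solution by $O_*(\epsilon^2)$.*

*(b) $W_{J+1}$ is pure of amplitude $\epsilon$, $k_{J+1}=\ell T$, and $\|\Phi_{J+1}\|\lesssim1/k_0$.*

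*(c) $\mathcal U_{J+1}=\mathcal V\times\{|\sin\sigma_J|\le M^{-1/2}\}$ for a box $\mathcal V$, and $W_J=\cos\sigma_J+O_\prec(M^{-10})$ on $\mathcal V\times\mathbb T$.*

*(d) On $\mathcal U_{J+1}$ we have $|K_J|\sim1$, $\omega_{J+1}\sim-\ell$, $b_{J+1}\sim-\ell T\cos\sigma_J$, and*
$$\nabla u_{\le J}=-\cos\sigma_J\,e_J\otimes e_J^\perp+o(1),\qquad \nabla W_{\le J}=O(M^{-1/2}).$$

*Proof.* Write $z=z_J$, $\sigma=\sigma_J$ and $K=K_J$. We work on $|t|\le T$.

**Step 1: the background.** By (3.1), on $\mathcal U_j$ the vectors $K_1,\dots,K_j$ are parallel up to angles $O_*(\delta)$, and $\Xi_j\lessapprox\delta k_j$. Hence

$$V_lF\lessapprox\delta\|F\|,\qquad u[G]\cdot\nabla W_i\lessapprox\delta\|G\|. \tag{3.2}$$

Here $F$ is any regular function. The second bound holds for every profile $G$ if $i=0$, and for every profile $G$ with no level-$0$ part if $i\ge1$.

Let $\mathcal V$ be the box centred at $z_*$ with half-sides $M^{-10}/Q_i$. Let $s$ be the value of $\Sigma_K(u_{<J})$ at $(-T,z_*)$, so that $|s|\asymp M^{-2}$. By ripeness, (R1) and the time cost $\delta$, for $z\in\mathcal V$ we have

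$$\begin{gathered}W_J=\cos\sigma+O_\prec(M^{-10}),\qquad K=K(-T,z_*)+O_\prec(M^{-10}),\\ \Sigma_K(u_{<J})=s+O_\prec(M^{-12}),\qquad |\nabla u_{<J}|+|\nabla W_{<J}|\lesssim M^{-2}.\end{gathered} \tag{3.3}$$

The first estimate shows that $\mathcal V\subset\mathcal U_J$, which justifies the others. From now on, multiply the costs of $z$ by $M^{10}$, as (2.1) prescribes for height $J+1$.

Put $\beta_0=\frac5{13}\operatorname{sgn}s$ and $\beta(t)=\beta_0+\ell st$. Note that $\beta_0^2+\ell^2=1$. Solve $D_J\Phi\equiv0$ for $\Phi(t,z)$ by a Neumann series, using (3.2). As datum at $-T$ take
$$\big(\beta(-T)K-\ell K^\perp\big)(-T,z_*)\cdot(x-x_*),$$
cut off at distance $1/k_0$ from $x_*$. Let $P=\nabla\Phi$. By (2.6) with $v=0$, together with (3.2) and (3.3), on $\mathcal V$ we have

$$K^\perp\cdot P=-\ell+O_\prec(M^{-10}),\qquad K\cdot P=\beta(t)+O_\prec(M^{-10}). \tag{3.4}$$

Adjoin an angle $\vartheta$ realized by $\Phi$, so that $\nabla$ acquires the term $P\partial_\vartheta$. We seek $w(t,z,\sigma,\vartheta)$ such that

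$$\mathcal Lw+u[w]\cdot\nabla w\equiv0, \tag{3.5}$$

where
$$\mathcal Lw=\partial_tw+\sum_lV_lw+(u_J\cdot P)\partial_\vartheta w+u[w]\cdot\nabla W+\nu\Lambda^\gamma w.$$
The realization of $W+w$ will then have negligible residual.

**Step 2: pulses.** Write $w=\bar w+\tilde w$, where $\bar w$ is the mean in $\vartheta$. Put
$$\varphi=\vartheta-\ell t\sin\sigma.$$
Call $w$ a *pulse* if $\bar w$ is a profile, $\tilde w$ vanishes for $z\notin\mathcal V$, and the following hold.

- **(P1)** $w$ is regular in the coordinates $(t,z,\sigma,\vartheta)$, where $t,\sigma,\vartheta$ have costs $1/M,\ T,\ 1$.
- **(P2)** $w$ is regular in the coordinates $(t,z,\sigma,\varphi)$, where $t,\sigma,\varphi$ have costs $1,\ M,\ 1$.
- **(P3)** For every small $\eta>0$, $w$ is negligible on $\{t\le-M^{1+\eta}\}$, and $\tilde w$ is negligible on $\{t\ge M^{1+\eta},\ |\sin\sigma|\ge M^{\eta-1}\}$.

Pulses are preserved by products, derivatives, asymptotic sums, and multiplication by the coefficients of the background.

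They are also preserved by $\Lambda^d$. For $\bar w$ this was shown in §2.2. For $\tilde w$, apply Lemma 3 to the modes $e^{i(n\sigma+m\vartheta)}$. Their phase gradients satisfy $|nK+mP|\asymp|n|+|m|$, and $\Xi\lessapprox\delta$. This gives (P1), the support condition, and the first half of (P3).

For $t\le M^{1+\eta}$, conditions (P2) and (P3) show that $\sigma$ has cost $M^{1+\eta}$ in both coordinate systems. The expansion acts diagonally on the modes, so it preserves this property.

For $t\ge M^{1+\eta}$, cut $\tilde w$ off to $|\sin\sigma|\le2M^{\eta-1}$ and apply Lemma 3 to the modes $e^{im\varphi}$ instead. The phase gradients now have size $|m|t$, while $\Xi\asymp M$. The expansion is local, so it preserves the cost $M$ and the localization in $\sigma$. Since $\eta$ is arbitrary, (P2) and (P3) follow.

For pulses with $\bar w=0$, the same proof applies to the model multipliers
$$e^{i(n\sigma+m\vartheta)}\mapsto\mathfrak m(\xi)e^{i(n\sigma+m\vartheta)},\qquad \xi=(n+m\beta(t),\,m\ell),$$
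by realizing $\sigma$ and $\vartheta$ as linear functions on $\mathbb R^2$. Note that $|\xi|\ge\ell$. Let $\Lambda_t$ be the model multiplier with symbol $|\xi|$.

By the first expansion and (3.4),
$$\Lambda^{-1}\tilde w=\Lambda_t^{-1}\tilde w+O_\prec(M^{-9}\|\tilde w\|),\qquad u[\tilde w]\prec\|\tilde w\|.$$
For the second bound, the leading symbol is $i\operatorname{sgn}(n)e_J^\perp+O(|m|/(1+|n|))$, and only $|m|\le M^\eta$ and $|n|\le M^\eta T$ matter.

Also, $u_J\cdot P=\ell\sin\sigma+O_\prec(M^{-10})$ and $\partial_\sigma W_J=-\sin\sigma+O_\prec(M^{-9})$. Together with (3.2) and (3.3), this gives

$$\mathcal L\tilde w=\mathcal L_0\tilde w+O_\prec(M^{-2}\|\tilde w\|),\qquad \mathcal L_0=\partial_t+\ell\sin\sigma\,\partial_\vartheta(1-\Lambda_t^{-1}). \tag{3.6}$$

The largest error is $u[\tilde w]\cdot\nabla W_{<J}$.

**Step 3: solving the model equation.** In this step all pulses have mean zero in $\vartheta$. Let $D=\partial_t+\ell\sin\sigma\,\partial_\vartheta$, and let $D^{-1}$ be integration from $-T$ at fixed $\varphi$.

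The operator $D^{-1}$ preserves (P2). It preserves (P1) because it commutes with $\partial_t$ up to $\equiv$. For $h=D^{-1}F$ we have
$$\ell\sin\sigma\,\partial_\vartheta h=F-\partial_th.$$
Iterating this identity gains $M^{-\eta}$ at each step in the second region of (P3). So $h$ is a pulse. The same identity and (R1) give
$$|h|\prec\min\big(M^{1.1},\,M^{0.1}/|\sin\sigma|\big)\|F\|.$$
In particular, every Fourier coefficient of $h$ is $O_\prec(M^{0.1}\|F\|)$.

Let $\Pi$ be the projection on the modes $(n,m)=(0,\pm1)$. These modes have $|\xi|=1+o(1)$. All other modes with $m\neq0$ have $|\xi|\ge\sqrt{208}/13-o(1)>1.1$. Let $E$ be a model multiplier whose symbol is $(|\xi|-1)^{-1}$ for $|\xi|\ge1.1$ and $0$ for $|\xi|\le1.05$. Then $(\Lambda_t-1)E=1-\Pi$. Summing Fourier coefficients gives

$$\|D^{-1}F\|\prec M^{1.1}\|F\|,\qquad \|ED^{-1}F\|+\|\Pi D^{-1}F\|\prec M^{0.1}\|F\|. \tag{3.7}$$

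Thus $\partial_tED^{-1}$ gains $M^{-0.9}$, and we can define
$$\mathcal R=D^{-1}(1+\partial_tED^{-1})^{-1}.$$
It satisfies $(D+\partial_tE)\mathcal RF\equiv F$ and obeys the bounds (3.7).

The range of $\Pi$ consists of the functions $g=\operatorname{Re}(g_1(t,z)e^{i\vartheta})$, where $g_1$ is supported in $\mathcal V$, regular with time cost $1/M$, and negligible for $|t|\ge M^{1+\eta}$ for every $\eta$. We claim that for such $g$,

$$\Pi D^{-1}g=\ell^{-1}g+O_\prec(M^{-2}\|g\|). \tag{3.8}$$

Indeed, we may cut $g_1$ off to $|t|<T$. Averaging in $\sigma$ shows that $\Pi D^{-1}$ convolves $g_1$ in time with $\mathbf 1_{t>0}\,\mathsf J_0(\ell t)$, where $\mathsf J_0$ is the Bessel function. The Fourier transform of this kernel is locally integrable and bounded at infinity. It equals $(\ell^2-\tau^2)^{-1/2}$ for $|\tau|<\ell$. The part of $g_1$ with time frequencies $|\tau|\ge M^{\eta-1}$ is negligible. This proves (3.8).

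To solve $\mathcal L_0w\equiv F$, take $g$ in the range of $\Pi$ and set
$$h=\mathcal R(F-\partial_tg),\qquad \psi=g+Eh,\qquad w=\psi+h.$$
If $\Pi h\equiv(\Lambda_t-1)g$, then $w\equiv\Lambda_t\psi$, and therefore $\mathcal L_0w\equiv Dh+\partial_t\psi\equiv F$.

On the range of $\Pi$ we have $\Lambda_t-1=\beta_0\ell st+O(M^{-1.8})$. By (3.7) and (3.8), the condition on $g$ therefore reads

$$\partial_tg+\mu^2t\,g+\mathcal Eg\equiv\ell\,\Pi\mathcal RF,\qquad \mu^2=\ell^2\beta_0s\asymp M^{-2}. \tag{3.9}$$

Here $\mathcal E$ is linear, preserves the range of $\Pi$, and satisfies $\|\mathcal Eg\|\prec M^{-1.8}\|g\|$.

The essential point is that $\mu^2>0$. The operator $\partial_t+\mu^2t$ has the right inverse
$$\mathcal Gg(t)=\int_0^te^{-\mu^2(t^2-t'^2)/2}g(t')\,dt',$$
of norm at most $T$. This inverse preserves the range of $\Pi$. Decay for $|t|\ge M^{1+\eta}$ follows by splitting the integral at $t/2$, and time regularity follows from the differential equation.

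So a Neumann series solves (3.9), with $\|g\|\prec M^{1.2}\|F\|$. We obtain a right inverse of $\mathcal L_0$ of norm $O_\prec(M^{1.3})$.

There is also a nonzero solution with $F=0$. Let $\chi(z)$ be a regular cutoff supported in $\mathcal V$, with $0\le\chi\le1=\chi(z_*)$. Take
$$g_0=\chi e^{-\mu^2t^2/2}\cos\vartheta,\qquad g=(1+\mathcal G\mathcal E)^{-1}g_0.$$
This yields a pulse $w^0$ with
$$\mathcal L_0w^0\equiv0,\qquad w^0=g_0-D^{-1}\partial_tg_0+O_\prec(M^{-0.6}),\qquad \|w^0\|\lesssim1.$$
At time $T$, with $X=\ell\mu^{-1}\sin\sigma$,

$$\begin{aligned}w^0(T)&=-\chi\int_{\mathbb R}\partial_t\big(e^{-\mu^2t^2/2}\big)\cos(\varphi+\ell t\sin\sigma)\,dt+o(1)\\&=-\sqrt{2\pi}\,\chi\,Xe^{-X^2/2}\sin\varphi+o(1).\end{aligned}$$

Hence $\|w^0(T)\|\to\sqrt{2\pi/e}$.

**Step 4: the full equation.** By (3.6) and a Neumann series, $\mathcal L$ has a right inverse $\mathcal L^{-1}$ of norm $O_\prec(M^{1.3})$ on pulses with $\bar w=0$. The pulse
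$$w^1=w^0-\mathcal L^{-1}\mathcal Lw^0=w^0+o(1)$$
satisfies $\mathcal Lw^1\equiv0$. It contains only the modes $e^{\pm i\vartheta}$, since all the operators commute with translations in $\vartheta$.

On pulses independent of $\vartheta$, (3.2) gives $\mathcal L=\partial_t+\mathcal N+O_*(\delta)$, where
$$\mathcal N\bar w=u[\bar w_0]\cdot\nabla(W-W_0)$$
and $\bar w_0$ is the level-$0$ part of $\bar w$. The operator $\mathcal N$ has norm $O_*(1)$. It depends only on the level-$0$ part, and its values have no level-$0$ part. So with $I=\int_{-T}^t$, the operator $I-I\mathcal NI$ is a right inverse of $\partial_t+\mathcal N$.

Consequently $\mathcal L$ has a right inverse of norm $O_*(1)$ on all pulses. Since $u[w]\cdot\nabla w'\lessapprox\|w\|\|w'\|$, iterating
$$w=\sqrt{e/2\pi}\;\epsilon w^1-\mathcal L^{-1}(u[w]\cdot\nabla w)$$
and using (R3) solves (3.5). The solution is $w=\sqrt{e/2\pi}\,\epsilon w^1+O_*(\epsilon^2)$.

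At time $-T$ this pulse is negligible. At time $T$, add $\bar w$ to the old layers and set
$$\sigma_{J+1}=\varphi,\qquad \Phi_{J+1}=\Phi-\ell T\sin\sigma,\qquad W_{J+1}=\tilde w.$$
By (P3), cutting $\tilde w$ off to $|\sin\sigma|\le M^{-1/2}$ is a negligible change. By (P2), the costs are those of (2.1). Finally, $K_{J+1}=P-\ell T\cos\sigma\,K$ and $\Xi_{J+1}\asymp M$, so (2.2) holds. Properties (a)–(d) now follow from (2.4), (3.3) and (3.4). ∎

## 4. Shearing the new layers

The next definition concerns a single value of $M$ and has no hidden constants. An *$(M,L)$-state* consists of the data of a tower of height $4$ on the standard torus, subject to these conditions.

- **(S1)** It is ripe with amplitude $A\in[R^{-1/10},1]$ and frequency $k=k_4\in[R^p,R^{2p}]$.
- **(S2)** $k_0\ge1$, $\ k_1\ge R^{3/5}k_0$, $\ k_2\ge k_1/\delta$, $\ k_3\ge R^{4/5}k_2$, and $\delta^{-3/2}\le k_4/k_3\le\delta^{-3}$.
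- **(S3)** On $\mathcal U_j$ we have $\big||K_j|/k_j-1\big|\le2^{-j}$, and $|\omega_j|\le k_0k_j$ if $j\ge2$.
- **(S4)** $\|W_j\|\le M$, and $k_j\|W_j\|\le MAk$ if $j\ge1$.
- **(S5)** $|\partial^\alpha\Phi_j|$ and $|\partial^\alpha W_j|$ are at most $R^{3p}(|\alpha|!)^2Q^\alpha$ for all $\alpha$.

A sequence of states with $M\to\infty$ is a tower in the sense of §2. Fix such a sequence, and pass to the units given by $A$ and $k$. Then
$$k_4=1,\qquad k_0\le R^{-7/5},\qquad \nu\lesssim R^{-3.9}.$$

We introduce reference sizes. For the old layers put
$$a_0=M/A,\qquad a_j=\min(a_0,M/k_j)\quad(1\le j\le4),\qquad \Omega_j=k_0k_j\quad(0\le j\le4).$$
For the two new layers put $\epsilon=\delta^2$ and $t_1=M^2/(\ell\epsilon)$. Let $t_c\sim t_1$ and $\epsilon'\in[\delta^3,\delta^2]$; both are chosen in §5. Define

$$\begin{aligned}a_5&=\epsilon,& k_5(t)&=\ell t,& \Omega_5&=\ell,\\ a_6&=\epsilon\epsilon',& k_6(t)&=k_5(t)\,M^4\epsilon^{-1}\log(t/t_c),& \Omega_6&=\ell^3t_1^2.\end{aligned}$$

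Set $N_j=k_j/k_{j-1}$ and $\zeta_j=\Omega_j/k_j$. The number $\zeta_j$ will bound derivatives along the level lines of $\phi_j$. With $A_4=1$ and $A_5=\epsilon$,

$$\dot N_j=\Omega_jA_{j-1}/k_{j-1},\qquad\text{that is,}\qquad A_{j-1}\zeta_j=\dot N_j/N_j\qquad(j=5,6). \tag{4.1}$$

We consider towers on $[t_0,R]$ in three cases.

| Height | Initial time | Time cost |
|---|---|---|
| $J=4$ | $t_0=-T$ | $1/R$ |
| $J=5$ | $t_0=T$ or $t_0=t_1$ | $1/t_0$ |
| $J=6$ | $N_6(t_0)\sim\ell T$ | $1/(t_0-t_c)$ |

In each case $a_j$ is nonincreasing in $j$, $\zeta_j$ is nondecreasing in $j$, and $\zeta_j=o(k_{j-1})$ for $j\ge2$. Also $\zeta_{j-1}\lessapprox\delta^2\zeta_j$ for $j=5,6$.

Put $\rho(t)=\sum_{l\le J}a_l\zeta_l$. We have $a_0k_0R\le MR^{-3/10}$ and $k_J\le R^2$. Together with (4.1), this gives

$$\int_{t_0}^R\big(\rho+\nu k_J^\gamma\big)\,dt\lessapprox\delta^2. \tag{4.2}$$

Call a tower *good at time $t$* if it has the frequencies $k_j(t)$ and satisfies the following.

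- **(G1)** For $j\le4$: $\|W_j\|\lesssim a_j$, and $|\omega_j|\lesssim\Omega_j$ on $\mathcal U_j$.
- **(G2)** For $5\le j\le J$: $W_j$ is pure of amplitude $a_j$, and on $\mathcal U_j$,
$$|\sin\sigma_{j-1}|\le M^{-1/2},\qquad \omega_j\sim-\Omega_j,\qquad b_j\sim-N_j\cos\sigma_{j-1}.$$
- **(G3)** If $J\ge5$: $|K_4|\sim1$ on $\mathcal U_5$, and the following holds on $\mathcal U_j$ for $j=5$:
$$\begin{gathered}\nabla u_{<j}=-A_{j-1}k_{j-1}\big(\cos\sigma_{j-1}\,e_{j-1}\otimes e_{j-1}^\perp+o(1)\big),\\ \nabla W_{<j}\prec M^{-1/2}A_{j-1}k_{j-1}.\end{gathered} \tag{4.3}$$
- **(G4)** If $J=6$: for a constant $A_*\sim\epsilon$, we have $W_5=A_*\cos\sigma_5+O_\prec(M^{-1/2}\epsilon)$ whenever $z_5$ lies in the projection of $\mathcal U_6$.

For $j=5,6$ these conditions imply $|K_j|\sim k_j$ and $e_j=\pm e_{j-1}+o(1)$ on $\mathcal U_j$. They also imply (4.3) for $j=6$. To see this, use (2.4), the purity of $W_5$, (G4), and $\epsilon k_5\gtrsim M^2$.

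**Proposition 5.** *A tower that is good at time $t_0$ is the initial value of a solution on $[t_0,R]$ that is good at all times. Each $\|\Phi_j\|$ changes by at most a bounded factor, up to a negligible error. For $j\le4$,*

$$W_j-W_j(t_0)\lessapprox\delta a_j,\qquad K_j-K_j(t_0)\lessapprox\delta k_j\quad\text{on }\mathcal U_j. \tag{4.4}$$

*Proof.* For a profile $F$ of level $j$, put $B_jF=u[F]\cdot\nabla W_{<j}$, which again has level $j$. Set $B_0=0$. Then
$$\sum_lV_lW=\sum_jB_jW_j+\sum_{l\le i}V_lW_i.$$

Let $Y=\sum Y_j$ be a time-dependent profile with $Y(t_0)=0$ and $\max_j\|Y_j\|/a_j\le\delta$. By induction on $j$ we solve

$$D_j\Phi_j\equiv0,\qquad W_j+\int_{t_0}^tB_jW_j\equiv W_j(t_0)+Y_j, \tag{4.5}$$

with the given initial phases. We show that the result is good and satisfies (4.4) for every such $Y$. At the end we choose $Y$.

For $j=0$, take $W_0=W_0(t_0)+Y_0$. In the estimates below, norms are taken at a fixed time.

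**Tangential derivatives.** Suppose that the bounds on $K_n$ and $\omega_n$ are known for $n\le l$. The sine of the angle between $K_{n-1}$ and $K_n$ is $O(\zeta_n/k_{n-1})$. Adding angles gives $|K_i^\perp\cdot K_n|\lesssim k_l\zeta_l$ on $\mathcal U_l$ for all $i,n\le l$.

Let $F(z_l,\sigma_l)$ be regular and let $G$ be a profile of level $l$. Then, for $i\le l$, on $\mathcal U_l\times\mathbb T$,

$$K_i^\perp\cdot\nabla F\lessapprox k_l\zeta_l\|F\|,\qquad u[G]\cdot K_i\lessapprox\zeta_l\|G\|,\qquad u[G]\cdot\nabla F\lessapprox\zeta_l\|G\|\|F\|. \tag{4.6}$$

The second bound is the first with $F=\Lambda^{-1}G$, and the third follows from the second. Once $\|W_l\|\lesssim a_l$ is known, we also get $V_lF\lessapprox\rho\sup|F|$ for every regular $F$ on a thick set.

**The phase.** Suppose that the levels below $j$ have been constructed. By the last bound and (4.2), a Neumann series solves $D_j\Phi_j\equiv0$, with the stated bound on $\|\Phi_j\|$. For $j=1$, the equation $D_1K_1\equiv-(\nabla u_0)K_1$ gives the bound on $K_1$ in (4.4).

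For $j\ge2$, apply (2.6) with $K=K_{j-1}$, $P=K_j$ and $v=u_{j-1}\cdot K_{j-1}$. By (4.6) and (R1),
$$v\lessapprox\rho,\qquad \nabla v\lessapprox k_{j-1}\rho,\qquad K_{j-1}^\perp\cdot\nabla v\lessapprox k_{j-1}\zeta_{j-1}\rho.$$
Let $Z$ be the supremum of $|\omega_j|/\Omega_j+|b_j|/N_j$ on $[t_0,R]\times\mathcal U_j$. Since $\zeta_{j-1}\le\zeta_j\le k_{j-1}$, we obtain

$$\partial_t\omega_j\lessapprox\rho\,\Omega_jZ,\qquad \partial_tb_j+\frac{\omega_j\Sigma_{K_{j-1}}(u_{<j})}{|K_{j-1}|^2}\lessapprox\rho N_jZ. \tag{4.7}$$

In particular, $\omega_j=\omega_j(t_0)+O_*(\delta^2\Omega_jZ)$.

For $j\le4$ we have $\nabla u_{<j}\lessapprox a_0k_{j-1}$, so the shear term in (4.7) is also $O_*(\rho N_jZ)$. Thus $Z\lesssim1$, and the bounds on $\omega_j$ and $K_j$ follow.

For $j\ge5$, (4.1) and (4.3) show that the shear term equals
$$-(\omega_j/\Omega_j)\,\dot N_j\,(\cos\sigma_{j-1}+o(1)).$$
Since $N_j$ is increasing, integration gives $Z\lesssim1+O_*(\delta^2Z)$, so $Z\lesssim1$. It then gives $\omega_j\sim-\Omega_j$ and $b_j\sim-N_j\cos\sigma_{j-1}$. In both cases (2.2) holds at level $j$.

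**The layer, for $j\le4$.** By (4.6), $B_jF\lessapprox\rho\|F\|$. So (4.5) is solvable, and (4.4) and (G1) hold.

For these layers $a_jk_j\le M$ and $\Xi_j\lessapprox\delta k_j$. By (2.4) and (4.4), $\nabla u_{<5}$ and $\nabla W_{<5}$ therefore change by $O_*(\delta)$. Hence (G3) persists.

**The layer, for $j=5,6$.** Here we need a sharper bound on $B_j$. With $e=e_{j-1}$, write
$$B_jF=(u[F]\cdot e)(e\cdot\nabla W_{<j})+(u[F]\cdot e^\perp)(e^\perp\cdot\nabla W_{<j}).$$
Separating the derivative in $\sigma_j$ and using (2.3) and (4.6),
$$u[F]\cdot K_{j-1}=-\omega_j\partial_j\Lambda^{-1}F+O_*(\zeta_{j-1}\|F\|)\prec\zeta_j\|F\|.$$
By (4.3) and (4.1), the first product is thus $O_\prec\big(M^{-1/2}(\dot N_j/N_j)\|F\|\big)$.

For the second product, (4.6) gives $e_4^\perp\cdot\nabla W_{<5}\lessapprox\rho$. When $j=6$, it also gives $e_5^\perp\cdot\nabla W_5\lessapprox\rho$. Since $|e_5^\perp\cdot e_4|\lesssim1/t$, (4.3) then yields
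$$e_5^\perp\cdot\nabla W_{<6}=O_*(\rho)+O_\prec(M^{-1/2}/t).$$
So the time integral of the norm of $B_j$ is $O_\prec(M^{-1/2})$.

A Neumann series now solves (4.5), with $W_j=W_j(t_0)+O_\prec(M^{-1/2}a_j)$. The operator $B_j$ preserves each Fourier mode in $\sigma_j$. Hence the modes other than $\pm1$ remain $O_*(\delta a_j)$. This proves (G2) and (G4), and completes the induction.

**The choice of $Y$.** Define
$$\mathcal TY=-\int_{t_0}^t\Big(\sum_{l\le i}V_lW_i+\nu\Lambda^\gamma W\Big).$$
A term $V_lW_i$ with $l\le i$ has size $O_*(\rho a_i)$ and contains only levels $j\le i$, for which $a_i\le a_j$. By (4.2),
$$\|(\mathcal TY)_j\|\lessapprox\delta^2a_j.$$

The construction is unchanged if $Y$ depends regularly on an extra parameter. Each step is determined up to $\equiv$ by its input, so it commutes with evaluation of the parameter. Lemma 1 gives $Y\equiv\mathcal TY$. For this $Y$, (4.5) is equivalent to (2.5). ∎

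## 5. The cascade

Let $q=1+1/p$ and $q'\in\{q,\sqrt q\}$. Put $M'=M^{q'}$ and $L'=Lq/q'$, so that $R'=R^q$.

**Proposition 6.** *Take any sequence of $(M,L)$-states with $M\to\infty$, with realizations $g$. For large $M$ there is an $(M',L')$-state with amplitude $A'\ge\delta^5A$ and realization $g'$, such that $g\rightsquigarrow g'$ in time at most $1/R$. Moreover, there are two points at distance at most $4/k$ at which the values of $g$ differ by at least $A$.*

*Proof.* We use the units of §4.

**First birth.** Apply Proposition 5 with $J=4$. By (S2)–(S4), the resulting solution satisfies (3.1). Proposition 4 with amplitude $\epsilon$ gives a tower of height $5$ that is good at time $T$. Evolve it by Proposition 5 up to time $t_1$.

**Second birth.** At time $t_1$, choose $z_*$ where the first harmonic of $W_5$ is largest. Translate $\sigma_5$, and $\Phi_5$ with it, so that this harmonic is $A_*\cos\sigma_5$. Put $k_*=|K_5(z_*)|$. Then
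$$A_*\sim\epsilon,\qquad k_*\sim\ell t_1,\qquad A_*k_*\sim M^2.$$
By (G2) and (G3), the tower is ripe with amplitude $A_*$ and frequency $k_*$.

Restart Proposition 5 at $t_0=t_1$. In the units given by $A_*$ and $k_*$, the time cost is below $\delta$ and (3.1) holds. For the latter, note that $k_4/k_5$ and $|\omega_5|/(k_4k_5)$ are $O(1/t_1)$, and that the new dissipation coefficient is $O(\nu/\epsilon)$. Set
$$t_c=t_1+\frac{T}{A_*k_*},\qquad t_2=t_1+\frac{2T}{A_*k_*},\qquad \epsilon'=\frac{M'^2}{N_6(R)}=\frac{\delta^2M^{2q'-4}}{\log(R/t_c)}.$$
Then $N_6(t_2)\sim\ell T$. Proposition 4 with amplitude $\epsilon'$ gives a tower of height $6$ that is good at time $t_2$.

**Shearing.** Evolve this tower by Proposition 5 up to time $R$. In the original units, the total time is $(R+T)/(Ak)\le1/R$.

At time $R$ we have $a_6k_6=M'^2a_5k_5$. Choose the marked point for $W_6$ as before. By purity and (4.3) with $j=6$, the tower is ripe *with $M'$ in place of $M$*. In the original units, its amplitude and frequency satisfy
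$$A'\sim\epsilon\epsilon'A,\qquad k'\sim k\,k_6(R).$$
So $\delta^5A\le A'\le A$ and $Rk\le k'\le R^2k$. Since $5/L\le(q-1)/10$ and $p+1=pq$, condition (S1) holds for $(M',L')$.

**Removing the two oldest angles.** Substitute $\sigma_1=\phi_1(x)$ and $\sigma_2=\phi_2(x)$. This commutes with $\nabla$ and $\Lambda^d$. Take $W_0+W_1+W_2$ as the new level $0$, and renumber the levels $3,\dots,6$ as $1,\dots,4$. In the units of §4, take
$$k_0'=R^{-7/10},\qquad k_1'=k_3,\qquad k_2'=k_4,\qquad k_3'=k_5(R),\qquad k_4'=k'/k.$$
The substituted layers are regular with $x$-cost $\Xi_3\lessapprox R^{-4/5}$, so $M^2\Xi_3\le k_0'$.

The sets and phases need a small adjustment. For $j\ge3$, let $X_j$ be the set of $x$ such that $(x,\phi_1,\phi_2)$ lies in the projection of $\mathcal U_j$. Let $X_j'$ be the union of the closed squares of side $1/k_0'$ at distance at least $1/(M\Xi_3)$ from the complement of $X_j$. Use $X_j'$ as the new $x$-factor of $\mathcal U_j$. The new sets are thick and nested.

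By (R2), cutting $W_j$ off to $X_j'$ is a negligible change. Multiply the phases by a cutoff that is supported in $X_3$ and equals $1$ near $X_3'$. All functions are now globally regular with $x$-cost $M\Xi_3$.

We check (S2)–(S4), using $q\le1.1$ and $L\ge500$.

- For (S2), $k_1'/k_0'\ge\delta^3R^{7/10}\gg R'^{3/5}$ and $k_2'/k_1'\ge\delta^{-3/2}$. Also $k_3'/k_2'=\ell R$ and $k_4'/k_3'\sim M^4\delta^{-2}\log(R/t_c)$. In the original units $k_0'\ge1$.
- For (S3), the bounds on $|K_j|$ follow from (4.4), (G2) and the shift of indices. The bounds on $\omega_j$ hold because $\zeta_4,\zeta_5(R),\zeta_6(R)\le\delta^{-2}/R=o(k_0')$.
- For (S4), the layers have size $O(M)=o(M')$ in the original units. Also $a_jk_j\lesssim a_6k_6$ for all $j\ge1$.

**Restoring (S5).** By (2.1), every function is regular with costs at most $M^{-2c}Q_i'$, where the $Q_i'$ are the costs of an $(M',L')$-state. All suprema are $O(R^{3p})=o(R'^{3p})$.

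Truncate the Fourier series of each phase and each layer at the frequencies $M^{-c}Q_i'$. Then multiply each layer of level $j\ge1$ by a cutoff supported in $\mathcal U_j$. Choose the cutoff equal to $1$ outside a boundary collar of widths $O(M^c/Q_i')$, by convolving an indicator function with a rescaled fixed Gevrey-$2$ bump.

Both changes are negligible, the second by (R2). Bernstein's inequality and the Leibniz rule now give (S5). The other inequalities hold with room to spare, so they survive, after negligible adjustments of $k'$ and $k_4'$. By Lemma 2, $g\rightsquigarrow g'$.

**The two points.** Return to the initial state and the box $\mathcal V$ of (3.3). On it, $K_j=K_j(z_*)+o(k_j)$. Start at $x_*$. For $j=1,2,3$ in turn, move a distance $O(1/k_j)$ along $K_j(z_*)$ until $\phi_j$ equals the corresponding coordinate of $z_*$. Each move changes the earlier variables by $O(\Xi_j/k_j)=O_*(\delta)$ in cost units. So we end well inside $\mathcal V$.

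Now move along $K_4(z_*)$, first to a point where $\phi_4=0$ and then to the next point where $\phi_4=\pi$, modulo $2\pi$. These two points are at distance $\pi+o(1)$. Between them, $W_4$ changes by $2+o(1)$ and $W_{<4}$ changes by $O(M^{-2})$. Returning to the original units proves the claim. ∎

### Proof of the Theorem

**States exist for all large $M$.** Fix two Gevrey-$2$ functions on $\mathbb T^2$. Let $\chi$ be supported in $[-1,1]^2$, with $0\le\chi\le1=\chi(0)$, and let $\phi$ equal $x_2$ on that square. Take
$$(k_0,\dots,k_4)=(M,\ R,\ R^2,\ \delta^2R^p,\ R^p),\qquad \Phi_j=k_j\phi,\qquad \mathcal U_j=[-1,1]^2\times\mathbb T^{j-1}.$$
With $A=R^{-1/10}$, take
$$W_0=W_1=W_2=0,\qquad W_3=AM^{-2}\delta^{-2}\chi\cos\sigma_3,\qquad W_4=A\chi\cos\sigma_4.$$
By (2.4), this tower is ripe at $x=0$, $\sigma_3=0$. The other conditions are immediate.

**Uniformity.** Fix $N$, and put $L_m=50p\,q^{m/2}$. For each $m\ge0$ there is a threshold $\bar M_m$ with the following property. For every $(M,L_m)$-state with $M\ge\bar M_m$, and for either choice of $q'$:

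- the next state and the two points of Proposition 6 exist;
- the two realizations are joined exactly by a smooth path of duration at most $1/R$;
- the residual of this path vanishes to infinite order at both ends, and has $C^{N+m}_{t,x}$ norm at most $1/M$.

Otherwise, a sequence of counterexamples with $M\to\infty$ would contradict Proposition 6 and Lemma 2.

**Iteration.** Start with an $(M_0,L_0)$-state, where $M_0\ge\bar M_0$ is large. Given an $(M,L_m)$-state, use $q'=\sqrt q$ if $M\ge\bar M_{m+1}$; this raises $m$ by one. Otherwise use $q'=q$; this keeps $m$ fixed.

The process continues forever. Its parameters satisfy $M_n\to\infty$ and $R_n=R_0^{q^n}$, and therefore $m_n\to\infty$. The total duration is at most $\sum_n1/R_n$, which is finite and as small as we wish.

Concatenating the paths gives a smooth function $\theta$ on $[0,T_*)\times\mathbb T^2$, with $T_*<\infty$. Let $f$ be its residual. Then $\|f\|_{C^N}\le1/M_0$, and every derivative of $f$ tends to $0$ uniformly as $t\uparrow T_*$. So $f$ extends smoothly by zero.

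Subtracting the spatial means from $\theta$ and $f$ preserves (1.1) and at most doubles the norms of $f$. The maximum principle shows that $\theta$ is bounded.

**Blow-up.** Let $A^{(n)}$ and $k^{(n)}$ be the amplitude and frequency of the $n$-th state, and let $t^{(n)}$ be its time. Since $A^{(n+1)}\ge R_n^{-5/L_{m_n}}A^{(n)}$ and $L_{m_n}\to\infty$, we have $\log(1/A^{(n)})=o(\log R_n)$. Also $k^{(n)}\ge R_n^p$. For $0<\alpha\le1$, the two points of Proposition 6 give

$$\|\theta(t^{(n)})\|_{C^\alpha}\ge A^{(n)}\big(k^{(n)}/4\big)^\alpha\ge R_n^{p\alpha-o(1)}\longrightarrow\infty.$$

Smooth solutions of (1.1) are unique, by the $L^2$ energy estimate. This proves (b).

For (a), take $M_0$ so large that the cascade lasts less than the prescribed $T_*$, and translate it in time so that it ends at $T_*$. Extend $\theta$ backward to time $0$ as a smooth mean-zero function with $\theta(0)=\theta_0$, and define $f$ on the added interval by (1.1). ∎
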